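\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\uvect{\mathbf u}
\newcommand\wvect{\mathbf w}
\newcommand\nvect{\mathbf n}
\newcommand\evect{\mathbf e}
\newcommand\phivect{\boldsymbol\phi}
\newcommand\xivect{\boldsymbol\xi}
\newcommand\tauvect{\boldsymbol\tau}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\IM{Im}
\DeclareMathOperator\RE{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Uniform decay in plane thermoelasticity]
{The materials allowing uniform energy decay in plane linear thermoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

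\subjclass{74F05, 35B40, 37C83, 93D23}
\keywords{Thermoelasticity, uniform decay, Lam\'e system, billiards, brake orbits, Gaussian beams}

\begin{abstract}
We determine the isotropic materials from which one can make a smooth clamped plane body whose thermoelastic energy decays exponentially. They are exactly those with $\lambda<2\mu$, that is with Poisson ratio less than $1/3$. When $\lambda\ge2\mu$ the semigroup has norm one at all times, whatever the shape and the topology of the body. The obstruction is a theorem on billiards: every smooth bounded plane domain, convex or not, has either a double normal or a V--shaped brake orbit whose middle reflection has incidence angle larger than $30^\circ$. This angle is optimal.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}
\subsection{Presentation of the problem and literature overview}
Let $\Omega\subset\R^2$ be a bounded domain with $C^\infty$ boundary. The small motions of a clamped homogeneous isotropic thermoelastic body occupying $\Omega$ are governed by
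$$(\mathcal T)\qquad
\begin{cases}
\uvect_{tt}-\mu\Delta\uvect-(\lambda+\mu)\nabla\Div\uvect+\alpha\nabla\theta=0\quad&\text{in $(0,\infty)\times\Omega$,}\\
\theta_t-\Delta\theta+\beta\Div\uvect_t=0&\text{in $(0,\infty)\times\Omega$,}\\
\uvect=0,\quad\theta=0&\text{on $(0,\infty)\times\partial\Omega$,}
\end{cases}
$$
where $\uvect$ is the displacement and $\theta$ the temperature. The constants always satisfy
\begin{itemize}
\item[(A)] $\mu>0$, \quad $\lambda+\mu>0$, \quad $\alpha>0$, \quad $\beta>0$.
\end{itemize}
Problem $(\mathcal T)$ generates a contraction semigroup $\{S(t),\,t\ge0\}$ on the space $\mathcal H=H^1_0(\Omega)^2\times L^2(\Omega)^2\times L^2(\Omega)$ with the energy norm
$$\|(\uvect,\mathbf v,\theta)\|_{\mathcal H}^2=\int_\Omega\mu|\nabla\uvect|^2+(\lambda+\mu)|\Div\uvect|^2+|\mathbf v|^2+\frac\alpha\beta|\theta|^2 .$$
The energy is said to \emph{decay uniformly} if $\|S(t)\|\le Me^{-\varepsilon t}$ for some $M,\varepsilon>0$, or equivalently if $\|S(t)\|<1$ for some $t$.

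In one space dimension uniform decay holds, see \cite{Hansen}. In the plane an elastic wave has a longitudinal part $\nabla\chi$ and a transversal part $\nabla^\perp\psi$, with speeds
$$c_L=\sqrt{\lambda+2\mu}\qquad\text{and}\qquad c_T=\sqrt\mu,$$
and heat conduction only damps the first. Dafermos \cite{Dafermos} showed that the energy of each solution nevertheless tends to zero under the condition
\begin{itemize}
\item[(C)] no eigenfunction of $-\Delta$ in $H^1_0(\Omega)^2$ is divergence free.
\end{itemize}
The rate depends on the conversion of transversal waves into longitudinal ones at the boundary. At high frequency this conversion occurs when the incidence angle $\gamma$, measured from the normal, satisfies
$$0<\gamma<\gamma_c:=\arcsin(c_T/c_L).$$

The closest earlier work is by Lebeau and Zuazua \cite{LZ}. Using the decoupling method of \cite{HPL}, they reduced uniform decay to an observability inequality for the Lam\'e system. They proved that it fails in convex domains and, more generally, when there are arbitrarily long rays which are always reflected perpendicularly or almost tangentially. Koch \cite{Koch} showed that $\|S(t)\|\equiv1$ under a geometric condition satisfied by all convex domains. In the opposite direction, \cite{LZ} contains a sufficient condition for uniform decay in the plane, recalled in Theorem~\ref{thm:LZ} below, and an example due to Hulin in which it holds. The polarization effects which appear in three dimensions were analysed by Burq and Lebeau \cite{BL}.

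These results test a given body against a given material. They leave open the question of \emph{which materials admit a uniformly decaying body at all}. The two obstructions available in convex domains, double normals and rays gliding around the boundary, can both be absent from a non-convex one. Here we answer the question in the plane.

\subsection{Main results I: the threshold $\lambda=2\mu$}
\begin{thm}[\bf No shape gives uniform decay]\label{thm:no}
If $\lambda\ge2\mu$ then, for every bounded smooth domain $\Omega\subset\R^2$, one has $\|S(t)\|=1$ for all $t\ge0$.
\end{thm}

\begin{thm}[\bf Some shape gives uniform decay]\label{thm:yes}
If $\lambda<2\mu$ then there is a bounded smooth simply connected domain $\Omega\subset\R^2$ in which the energy decays uniformly.
\end{thm}

The inequality $\lambda<2\mu$ is equivalent to $\gamma_c>\pi/6$. In terms of the Poisson ratio $\nu=\lambda/(2\lambda+2\mu)$ of a body in plane strain, the two theorems read as follows.

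\begin{cor}\label{cor:iff}
A smooth bounded plane body with uniformly decaying energy exists if and only if $\nu<1/3$.
\end{cor}

\subsection{Main results II: brake orbits}
The threshold comes from billiard geometry. We denote by $\nvect$ the \emph{inward} unit normal on $\partial\Omega$.

\begin{definition}\label{def:orbits}
A \emph{double normal} is a segment $[a,b]\subset\overline\Omega$ with distinct endpoints on $\partial\Omega$ such that $\nvect(a)=-\nvect(b)=(b-a)/|b-a|$. It is allowed to touch $\partial\Omega$ between its endpoints.

A \emph{V--orbit} is a triple of non-collinear points $a,p,b\in\partial\Omega$ such that the open segments $(a,p)$ and $(p,b)$ lie in $\Omega$,
$$\nvect(a)=\frac{p-a}{|p-a|},\qquad\nvect(b)=\frac{p-b}{|p-b|},$$
and $\nvect(p)$ bisects the angle $\angle apb$. Its \emph{incidence angle} is $\frac12\angle apb$.
\end{definition}

A V--orbit is thus a periodic billiard trajectory $a,p,b,p,a,\dots$ which reverses its direction at $a$ and $b$.

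\begin{thm}[\bf Existence of a wide brake orbit]\label{thm:orbit}
Every bounded smooth domain $\Omega\subset\R^2$ has a double normal or a V--orbit with incidence angle larger than $\pi/6$. The constant $\pi/6$ cannot be replaced by a larger one.
\end{thm}

\begin{thm}[\bf Brake orbits prevent uniform decay]\label{thm:beam}
If $\Omega$ has a double normal, or a V--orbit with incidence angle larger than $\gamma_c$, then $\|S(t)\|=1$ for all $t\ge0$.
\end{thm}

\begin{rem}
Periodic and brake trajectories with few bounces in non-convex domains have been obtained by penalization, see \cite{BG,Irie}. The new point in Theorem~\ref{thm:orbit} is the bound on the angle. We obtain it by selecting a triple of points through the \emph{shortest} path joining them. The selection is in the spirit of the filling radius \cite{Gromov} and, for convex bodies, of \cite{Bezdek}.

The mechanism behind Theorem~\ref{thm:beam} is that of \cite{LZ,Koch}. We give a complete proof, using Gaussian beams \cite{Ralston}, which also covers double normals having arbitrary tangential contacts with the boundary. Theorem~\ref{thm:yes} combines the sufficient condition of \cite{LZ} with a domain which plays the role of Hulin's example in the whole range $\gamma_c>\pi/6$. We make no claim about three-dimensional bodies.
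\end{rem}

\noindent{\bf Organization of the paper.} Preliminaries are collected in \S~\ref{sec:prel}. In \S~\ref{sec:orbits} we find the brake orbits. The cases $\lambda\ge2\mu$ and $\lambda<2\mu$ are then treated in \S~\ref{sec:no} and \S~\ref{sec:yes}.

\section{Notation and preliminaries}\label{sec:prel}
\subsection{Notation}
Functions are complex valued, which does not change $\|S(t)\|$. We write $\mathbf v^\perp$ for the rotation of $\mathbf v$ by $\pi/2$, and $\nabla^\perp\psi=(\nabla\psi)^\perp$. The space $H^{-1}(\Omega)$ carries the norm dual to $\|\nabla\cdot\|_2$, so that
\begin{equation}\label{eq:div}
\|\Div\mathbf v\|_{H^{-1}}\le\|\mathbf v\|_2\qquad\text{for all }\mathbf v\in L^2(\Omega)^2 .
\end{equation}
We set $\square_c=\partial_t^2-c^2\Delta$ and $\mathcal L=\partial_t^2-\mu\Delta-(\lambda+\mu)\nabla\Div$. Then
\begin{equation}\label{eq:potentials}
\mathcal L\nabla^\perp\psi=\nabla^\perp\square_{c_T}\psi,\qquad\mathcal L\nabla\chi=\nabla\square_{c_L}\chi .
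\end{equation}

\subsection{The Lam\'e system}
For a displacement $\phivect$ we set
$$\|\phivect(t)\|_E^2=\int_\Omega\mu|\nabla\phivect|^2+(\lambda+\mu)|\Div\phivect|^2+|\phivect_t|^2 .$$
A \emph{Lam\'e wave} is a finite energy solution of $\mathcal L\phivect=0$ which vanishes on $\partial\Omega$. Its energy is constant. If $\mathbf U$ is smooth and vanishes on $\partial\Omega$ then, for $t\ge t_1$,
\begin{equation}\label{eq:duhamel}
\|(\phivect-\mathbf U)(t)\|_E\le\|(\phivect-\mathbf U)(t_1)\|_E+\int_{t_1}^t\|\mathcal L\mathbf U\|_2 .
\end{equation}

\begin{lem}\label{lem:compare}
For every Lam\'e wave $\phivect$ and every $T>0$,
$$\|S(T)(\phivect(0),\phivect_t(0),0)\|_{\mathcal H}\ge\|\phivect(0)\|_E-\Big(\frac{\alpha\beta}2\int_0^T\|\Div\phivect_t\|_{H^{-1}}^2\Big)^{1/2}.$$
\end{lem}
\begin{proof}
By density we may take data in the domain of the generator. Let $(\uvect,\theta)$ be the corresponding solution of $(\mathcal T)$ and set $\wvect=\uvect-\phivect$. Then $(\wvect,\theta)$ has zero data and solves $(\mathcal T)$ with the source $-\beta\Div\phivect_t$ in the second equation. Hence
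$$\frac d{dt}\|(\wvect,\wvect_t,\theta)\|^2_{\mathcal H}=-\frac{2\alpha}\beta\|\nabla\theta\|_2^2-2\alpha\RE\int_\Omega\Div\phivect_t\,\overline\theta\le\frac{\alpha\beta}2\|\Div\phivect_t\|_{H^{-1}}^2 .$$
We integrate and use the triangle inequality.
\end{proof}

\subsection{Rays}
A \emph{regular ray} is a billiard trajectory in $\overline\Omega$ which, in any bounded time interval, meets $\partial\Omega$ finitely many times and always transversally. Almost every initial position and direction generates a regular ray, see \cite[Chapter 6, \S~1]{CFS}.

In \S~\ref{sec:yes} we also use the \emph{generalized rays} of Melrose and Sj\"ostrand, parametrized by arc length, in a domain whose boundary has no contact of infinite order with its tangents. See \cite{MS} and \cite[\S~24.3]{Hormander}. We need the following properties. The word \emph{reflection} always means transversal reflection.
\begin{itemize}
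\item[(R1)] Generalized rays are reversible in time. They are straight in $\Omega$, obey the usual law at reflections, and go straight through a tangency at a strictly concave point of $\partial\Omega$.
\item[(R2)] Their acceleration is $\nvect$ times a nonnegative measure carried by the times spent on $\partial\Omega$.
\item[(R3)] They form a continuous flow on a compact space. In particular, a reflection persists under small changes of the ray, and its angle varies continuously.
\end{itemize}

The next result is the plane sufficient condition of Lebeau and Zuazua, combined with their reduction to the Lam\'e system. It is used only in the proof of Theorem~\ref{thm:yes}.

\begin{thm}[\bf see \cite{LZ}]\label{thm:LZ}
Let $\Omega\subset\R^2$ be a bounded smooth domain satisfying {\upshape(C)}, whose boundary has no contact of infinite order with its tangents. Suppose that, for some $T>0$, every generalized ray of length $T$ has a reflection with incidence angle in $(0,\gamma_c)$. Then the energy decays uniformly.
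\end{thm}

\section{Brake orbits}\label{sec:orbits}
In \S\S~\ref{sec:phases}--\ref{sec:minimal} we suppose that $\Omega$ \emph{has no double normal}, and we find a V--orbit with incidence angle larger than $\pi/6$.

\subsection{Phases}\label{sec:phases}
We identify $\R^2$ with $\C$ and assume $0\in\Omega$. Let $B$ be a closed disc centred at $0$ which contains $\overline\Omega$ in its interior. We set $Z=B\setminus\Omega$, a compact set with smooth boundary $\partial\Omega\cup\partial B$ and with $0\notin Z$.

For $a,b,c\in Z$ let $\ell(a,b,c)$ be the length of the shortest path visiting the three points. It is the sum of the two smallest among their mutual distances, and it is not less than the third. For $L>0$ we set
$$X_L=\{(a,b)\in Z^2:|a-b|<L\}.$$
A \emph{lift} on a subset of $Z^2$ is a continuous real function $\omega$ such that $\omega(a,b)$ is an argument of $b/a$. For a lift on $X_L$ the function
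$$d\omega(a,b,c)=\omega(a,b)+\omega(b,c)-\omega(a,c)$$
is continuous on $\{\ell<L\}$ with values in $2\pi\Z$. We call $\omega$ an \emph{$L$--phase} if $d\omega=0$ on $\{\ell<L\}$. In this case $\omega(a,a)=0$ and $\omega(b,a)=-\omega(a,b)$.

If $L\le\operatorname{dist}(0,Z)$, the principal argument is an $L$--phase, since its modulus is less than $\pi/2$. If $L>\operatorname{diam}B$ there is no lift on $X_L$, because $\partial B$ has no continuous argument. Therefore
$$L_*=\sup\{L:\text{an $L$--phase exists}\}\in(0,\infty),$$
and by restriction an $L$--phase exists for each $L<L_*$.

A vector is \emph{admissible} at $a\in Z$ if $a$ is an interior point of $Z$, or if the vector points strictly into $Z$. We shall use the following fact for a unit vector $\evect$ which points strictly into $B$ in case $a\in\partial B$:
\begin{equation}\label{eq:move}
\begin{gathered}
\text{unless $a\in\partial\Omega$ and $\nvect(a)=\evect$,}\\
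\text{there is an admissible vector $\mathbf v$ at $a$ with $\mathbf v\cdot\evect>0$.}
\end{gathered}
\end{equation}
Indeed one can take $\mathbf v=\evect-\nvect(a)$ if $a\in\partial\Omega$, and $\mathbf v=\evect$ otherwise. Since $B$ is strictly convex, \eqref{eq:move} applies whenever $\evect$ points from $a$ to another point of $B$.

A pair $(a,b)$ of distinct points of $\partial\Omega$ is \emph{critical} if $\nvect(a)=-\nvect(b)=(b-a)/|b-a|$. As there is no double normal, the segment joining a critical pair meets the interior of $Z$.

\begin{lem}\label{lem:extend}
There are $\varepsilon\in(0,L_*)$ and an antisymmetric lift $\omega$ on $X_{L_*+\varepsilon}$ such that
\begin{enumerate}
\item[i)] $d\omega=0$ on $\{\ell<L_*-\varepsilon\}$;
\item[ii)] if $(a,b)$ is critical and $L_*-\varepsilon\le|a-b|<L_*+\varepsilon$, then $d\omega(a,z,b)=0$ for some point $z\in Z$ of the open segment joining $a$ to $b$.
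\end{enumerate}
\end{lem}
\begin{proof}
Let $K$ be the compact, possibly empty, set of critical pairs with $|a-b|=L_*$. For $\rho>0$ let $U_\rho$ be the set of pairs in $Z^2$ whose segment contains an interior point of $Z$ at distance more than $\rho$ from both ends. These sets are open in $Z^2$, and by compactness $K\subset U_\rho$ for some $\rho$. We fix this $\rho$ and an open subset $V$ of $Z^2$, invariant under $(a,b)\mapsto(b,a)$, with $K\subset V$ and $\overline V\subset U_\rho$.

\smallskip\noindent{\bf Step 1. A shortening flow.}
The compact set $N=\{(a,b)\in Z^2:|a-b|=L_*\}\setminus V$ contains no critical pair. By \eqref{eq:move}, at each point of $N$ there is a pair of admissible vectors along which $|a-b|$ has negative derivative. The same constant vectors work at nearby points.

We patch them by a partition of unity, symmetrize and rescale. This gives a smooth compactly supported vector field on $\R^4$ whose flow $\Phi_t$, $t\ge0$, preserves $Z^2$ and commutes with the exchange of $a$ and $b$. Along the flow $|a-b|$ never increases, and it decreases at rate at least $1$ in a neighbourhood of $N$. By compactness, for all small $\varepsilon$ we have
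\begin{gather}
\Phi_{2\varepsilon}(X_{L_*+\varepsilon}\setminus V)\subset X_{L_*-\varepsilon},\label{eq:flow1}\\
\Phi_t(\overline V)\subset U_\rho\quad\text{for }0\le t\le2\varepsilon,\label{eq:flow2}
\end{gather}
and $V$ contains all critical pairs with $\big||a-b|-L_*\big|\le\varepsilon$. We fix such an $\varepsilon$ with $2\varepsilon<\min\{\rho,L_*\}$, and an $(L_*-\varepsilon)$--phase $\omega_0$.

\smallskip\noindent{\bf Step 2. Two extensions of $\omega_0$.}
For $(a,b)\in X_{L_*+\varepsilon}\setminus V$, we start from the value $\omega_0(\Phi_{2\varepsilon}(a,b))$, which is defined by \eqref{eq:flow1}, and continue the argument backwards along the flow line. This defines an antisymmetric lift $\omega_1$ on $X_{L_*+\varepsilon}\setminus V$. It agrees with $\omega_0$ where both are defined, since $X_{L_*-\varepsilon}$ is invariant under the flow.

For $(a,b)\in X_{L_*+\varepsilon}\cap U_\rho$ we choose $z$ on the segment as in the definition of $U_\rho$, and set
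$$\omega_2(a,b)=\omega_0(a,z)+\omega_0(z,b).$$
Both pieces are shorter than $L_*+\varepsilon-\rho<L_*-\varepsilon$, so this makes sense. The value does not depend on $z$. Indeed, if $z'$ is another choice lying between $z$ and $b$, then $d\omega_0(a,z,z')=d\omega_0(z,z',b)=0$. Locally one can take $z=a+s(b-a)$ with $s$ fixed, so $\omega_2$ is an antisymmetric lift. It agrees with $\omega_0$ on $X_{L_*-\varepsilon}\cap U_\rho$, because $\ell(a,z,b)=|a-b|$.

\smallskip\noindent{\bf Step 3. Gluing.}
Let $(a,b)\in X_{L_*+\varepsilon}\cap(\overline V\setminus V)$. By \eqref{eq:flow2}, $\omega_2$ is a lift along the whole flow line used to define $\omega_1(a,b)$, and it equals $\omega_0$ at the end of this line. Hence $\omega_1(a,b)=\omega_2(a,b)$. So $\omega=\omega_2$ on $\overline V$ and $\omega=\omega_1$ outside $V$ define a lift on $X_{L_*+\varepsilon}$ which extends $\omega_0$. This gives i), while ii) holds by the definition of $\omega_2$.
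\end{proof}

\subsection{A minimal triple}\label{sec:minimal}
\begin{prop}\label{prop:V}
If $\Omega$ has no double normal, it has a V--orbit with incidence angle larger than $\pi/6$.
\end{prop}
\begin{proof}
Let $\varepsilon$ and $\omega$ be given by Lemma~\ref{lem:extend}. We call a triple \emph{bad} if $\ell<L_*+\varepsilon$ and $d\omega\ne0$ on it. Since $\omega$ is antisymmetric, badness does not depend on the order of the points, and the points of a bad triple are distinct. Bad triples exist by the definition of $L_*$.

The bad triples form an open and closed subset of $\{\ell<L_*+\varepsilon\}$. Hence $\ell$ attains its minimum $\ell_0$ over them, and a minimizer is a local minimum point of $\ell$ on $Z^3$. By Lemma~\ref{lem:extend}--i) we have $\ell_0\ge L_*-\varepsilon$. We label a minimizer $a,p,b$ so that
$$\ell_0=|a-p|+|p-b| .$$
Since $\ell(a',p',b')\le|a'-p'|+|p'-b'|$ for all triples, $(a,p,b)$ is also a local minimum point of this last sum. Moving $a$ alone and $b$ alone, \eqref{eq:move} gives $a,b\in\partial\Omega$ and
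\begin{equation}\label{eq:ends}
\nvect(a)=\frac{p-a}{|p-a|},\qquad\nvect(b)=\frac{p-b}{|p-b|}.
\end{equation}
For any $z\in Z$ on the path from $a$ through $p$ to $b$, the four points have mutual distances at most $\ell_0$, and the definition of $d\omega$ gives
\begin{equation}\label{eq:four}
d\omega(a,p,b)=d\omega(z,p,b)-d\omega(z,a,b)+d\omega(z,a,p).
\end{equation}

\smallskip\noindent{\bf Step 1. The points are not collinear.}
Otherwise $p$ lies between $a$ and $b$, and by \eqref{eq:ends} the pair $(a,b)$ is critical with $|a-b|=\ell_0$. Take $z$ as in Lemma~\ref{lem:extend}--ii). Then $d\omega(z,a,b)=0$, while $\ell(z,p,b)<\ell_0$ and $\ell(z,a,p)<\ell_0$. By minimality all terms on the right of \eqref{eq:four} vanish, a contradiction.

\smallskip\noindent{\bf Step 2. The reflection law.}
The sum of the unit vectors pointing from $p$ to $a$ and to $b$ is now nonzero. It is the opposite of the gradient of $|a-p|+|p-b|$ with respect to $p$. Moving $p$ alone, \eqref{eq:move} shows that $p\in\partial\Omega$ and that $\nvect(p)$ has the direction of this sum.

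\smallskip\noindent{\bf Step 3. The legs lie in $\Omega$.}
Suppose that a point $z$ of the open segment $(a,p)$ is not in $\Omega$, so that $z\in Z$. Then
\begin{gather*}
\ell(z,a,p)=|a-p|<\ell_0,\qquad\ell(z,p,b)\le|z-p|+|p-b|<\ell_0,\\
\ell(z,a,b)\le|a-z|+|z-b|<\ell_0,
\end{gather*}
where the last inequality uses Step 1. Again \eqref{eq:four} contradicts minimality. The other leg is treated in the same way.

\smallskip\noindent{\bf Step 4. The angle.}
By our labelling, $ab$ is a longest side of the triangle. If $|a-b|=|p-b|$, then the order $p,a,b$ also realizes $\ell_0$, and \eqref{eq:ends} for this order shows that $\nvect(b)$ points to $a$. As $\nvect(b)$ points to $p$, this contradicts Step 1. Likewise $|a-b|\ne|a-p|$. So $ab$ is strictly the longest side, and $\angle apb>\pi/3$.
\end{proof}

\subsection{Long regular rays}
A double normal touching the boundary is not a regular ray. The next lemma, which holds for any $\Omega$, removes this difficulty.

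\begin{lem}\label{lem:long}
Under the hypothesis of Theorem~\ref{thm:beam}, for all $T,\eta>0$ there is a regular ray of length $T$, starting in $\Omega$, whose incidence angles not exceeding $\gamma_c$ have sum at most $\eta$.
\end{lem}
\begin{proof}
A V--orbit with incidence angle larger than $\gamma_c$ has this property, since its other incidence angles are $0$.

Let us then consider a double normal with endpoints $(0,0)$ and $(d,0)$, in coordinates $(x,y)$. Its intermediate contacts with $\partial\Omega$ form a compact set. This is the union of two disjoint compact sets $F_+$ and $F_-$, on which $\nvect=(0,\pm1)$. We choose $0<s_0<\dots<s_N<d$, none of them a contact, so that all contacts lie in $(s_0,s_N)$ and each interval $I=[s_{i-1},s_i]$ meets at most one of $F_+$, $F_-$.

We claim that a regular ray entering the strip above $I$ close to the axis, and almost parallel to it, stays so until it leaves the strip. By symmetry we may assume that $I$ misses $F_-$ and that the ray moves to the right. In a thin rectangle around $I$, the boundary is locally a graph with $\Omega$ above it. It lies in $\{y\le0\}$, because the double normal lies in $\overline\Omega$. Its inclination $\vartheta$ satisfies $|\vartheta|\le o(1)$ uniformly as $y\to0$.

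Let $\varphi$ be the inclination of the ray, and let $|y|,|\varphi|\le\varepsilon$ at the entrance. A reflection replaces $\varphi$ by $2\vartheta-\varphi$, which is larger than $\varphi$. So, while the ray moves to the right in the rectangle, $\varphi\ge-\varepsilon$ and $y\ge-\varepsilon-d\tan\varepsilon$. All reflection points therefore satisfy $-\varepsilon-d\tan\varepsilon\le y\le0$, and $\vartheta=o(1)$ there as $\varepsilon\to0$. After each reflection $\varphi\le2|\vartheta|+\varepsilon=o(1)$. This proves the claim, and shows that these reflections have incidence angle $\pi/2-o(1)$.

Near each endpoint of the double normal such a ray makes one reflection, with incidence angle $o(1)$, and comes back close to the axis. Hence, for fixed $T$, a regular ray of length $T$ starting close enough to the double normal has at most $T/d+2$ almost normal reflections, all the others being almost tangential. Such rays exist, since almost every ray is regular.
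\end{proof}

\section{Materials with $\lambda\ge2\mu$}\label{sec:no}
\subsection{Beams}
Let $c\in\{c_T,c_L\}$, and let $x(t)=x_0+c(t-t_0)\evect$ be a straight line with $|\evect|=1$. We set $\xivect=\evect/c$ and
$$\sigma=(x-x_0)\cdot\evect,\qquad y=(x-x_0)\cdot\evect^\perp,\qquad\Sigma=\sigma/c-(t-t_0).$$
Given $a_0,m_0\in\C$ with $\IM m_0>0$, and a small parameter $h>0$, we define
\begin{equation}\label{eq:beam}
\begin{gathered}
\psi=h^{3/2}a(\sigma)e^{i\Phi/h},\qquad\Phi=\Sigma+i\Sigma^2+\tfrac12m(\sigma)y^2,\\
m(\sigma)=\frac{m_0}{1+cm_0\sigma},\qquad a(\sigma)=\frac{a_0}{(1+cm_0\sigma)^{1/2}}.
\end{gathered}
\end{equation}
A \emph{transversal beam} is $\nabla^\perp\psi$ with $c=c_T$, and a \emph{longitudinal beam} is $\nabla\psi$ with $c=c_L$. Moving the base point $(t_0,x_0)$ along the line only changes $a_0$ and $m_0$. Below, $\varkappa$ denotes positive constants independent of $h$.

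\begin{lem}\label{lem:beam}
Every beam $\mathbf B$ satisfies $\|\mathcal L\mathbf B(t)\|_2=O(h^{1/2})$, locally uniformly in $t$. Moreover $\|\mathbf B(t)\|_E^2\le e(\mathbf B)+o(1)$ locally uniformly, with equality when $x(t)\in\Omega$, where
\begin{equation}\label{eq:energy}
e(\mathbf B)=\frac{\sqrt2\,\pi|a_0|^2}{c\sqrt{\IM m_0}} .
\end{equation}
\end{lem}
\begin{proof}
Let $r=|x-x(t)|$. We have $\IM m=\IM m_0/|1+cm_0\sigma|^2>0$, so $\IM\Phi\ge\varkappa r^2$ on bounded sets. Moreover
$$\square_c\psi=h^{3/2}e^{i\Phi/h}\big[-h^{-2}a\,(\Phi_t^2-c^2\nabla\Phi\cdot\nabla\Phi)+ih^{-1}(a\,\square_c\Phi-2c^2\nabla\Phi\cdot\nabla a)+\square_ca\big].$$
Since $m'=-cm^2$, the coefficient of $h^{-2}$ is $ca(m'+cm^2)y^2+O(r^3)=O(r^3)$. Since $2a'=-cma$, the coefficient of $ih^{-1}$ is $-c^2ma-2ca'+O(r)=O(r)$.

Against the Gaussian, each factor $r$ gains $h^{1/2}$, and each derivative loses at most $h^{-1}$. Hence $|\nabla\square_c\psi|\le Ce^{-\varkappa r^2/h}$, and the first assertion follows by \eqref{eq:potentials}.

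To leading order, the kinetic and the elastic energy densities of $\mathbf B$ both equal $c^{-2}h^{-4}|\psi|^2$. Integrating the Gaussian over the plane gives $\sqrt2\,\pi|a|^2/(c\sqrt{\IM m})$, and this quantity does not depend on $\sigma$.
\end{proof}

\subsection{One reflection}
Let the centre of a transversal beam $\mathbf B^{\rm in}$ reach $x_0\in\partial\Omega$ from $\Omega$ at time $0$, with incidence angle $\gamma\in[0,\pi/2)$, $\gamma\ne\gamma_c$. Let $\tauvect$ be the unit tangent at $x_0$ with $\tauvect^\perp=\nvect$. The vector $\xivect$ of the beam is
$$\xivect^{\rm in}=p\tauvect-k\nvect,\qquad|p|=\frac{\sin\gamma}{c_T},\qquad k=\frac{\cos\gamma}{c_T}.$$
We set
$$\xivect^{\rm out}=p\tauvect+k\nvect,\qquad\xivect^L=p\tauvect+q\nvect,\qquad q=(c_L^{-2}-p^2)^{1/2},$$
where $q>0$ if $\gamma<\gamma_c$, and $q\in i(0,\infty)$ if $\gamma>\gamma_c$. The numbers
\begin{equation}\label{eq:RQ}
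R=\frac{kq-p^2}{kq+p^2},\qquad Q=-\frac{2pk}{kq+p^2}
\end{equation}
satisfy $|R|\le1$ and
\begin{equation}\label{eq:cancel}
(\xivect^{\rm in})^\perp+R\,(\xivect^{\rm out})^\perp+Q\,\xivect^L=0 .
\end{equation}

\begin{lem}\label{lem:reflect}
Suppose that $\gamma\le\gamma_c/2$ or $\gamma>\gamma_c$. Then there are $t_1>0$, a transversal beam $\mathbf B^{\rm out}$ along the reflected line with $e(\mathbf B^{\rm out})\le e(\mathbf B^{\rm in})$, and a smooth field $\mathbf W$ such that $\mathbf U=\mathbf B^{\rm in}+\mathbf B^{\rm out}+\mathbf W$ vanishes on $[-t_1,t_1]\times\partial\Omega$ and, as $h\to0$,
$$\int_{-t_1}^{t_1}\|\mathcal L\mathbf U\|_2=o(1),\qquad\|\mathbf W(-t_1)\|_E=o(1),$$
$$\sup_{|t|\le t_1}\|\mathbf W(t)\|_E\le\begin{cases}C_0\,\gamma\,e(\mathbf B^{\rm in})^{1/2}+o(1)&\text{if }\gamma\le\gamma_c/2,\\o(1)&\text{if }\gamma>\gamma_c.\end{cases}$$
The constant $C_0$ depends only on $\lambda$ and $\mu$, and $t_1$ can be taken arbitrarily small.
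\end{lem}
\begin{proof}
All beams are based at $(0,x_0)$, and $a_0,m_0$ are the parameters of $\mathbf B^{\rm in}$. Near $x_0$ we use the distance $d$ from $\partial\Omega$ and the arc length $s$ along it, so that the boundary is $x_0+s\tauvect+\frac12k_0s^2\nvect+O(s^3)$.

\smallskip\noindent{\bf Step 1. The outgoing beams.}
Consider a beam with $\xivect\cdot\tauvect=p$, direction $\evect$ and parameter $m$. The second order Taylor polynomial in $(t,s)$ of its phase on the boundary is
$$\Phi_*(t,s)=ps-t+i(ps-t)^2+\tfrac12\big[k_0\,\xivect\cdot\nvect+m(\evect\cdot\nvect)^2\big]s^2 .$$
We define $\mathbf B^{\rm out}$ by the vector $\xivect^{\rm out}$, the amplitude $Ra_0$, and the value of $m$ for which $\Phi_*$ is the same as for $\mathbf B^{\rm in}$. If $\gamma\le\gamma_c/2$, we define a longitudinal beam $\mathbf B^L$ in the same way, with the vector $\xivect^L$ and the amplitude $Qa_0$.

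All these beams have the same value of $(\evect\cdot\nvect)^2\IM m$, which is positive. So $\IM\Phi_*$ is positive definite. By \eqref{eq:energy},
$$e(\mathbf B^{\rm out})=|R|^2e(\mathbf B^{\rm in}),\qquad e(\mathbf B^L)=|Q|^2\,\frac{c_T\,q}{\cos\gamma}\,e(\mathbf B^{\rm in})\le C_0^2\gamma^2e(\mathbf B^{\rm in}),$$
where the inequality follows from $|Q|\le2|p|/q$ and $\gamma\le\gamma_c/2$. We take $t_1$ so small that, for $|t|\le t_1$, the centres of these beams meet $\partial\Omega$ only at $t=0$.

\smallskip\noindent{\bf Step 2. The evanescent wave.}
If $\gamma>\gamma_c$ we set instead $\mathbf B^L=\nabla\chi$, where
$$\chi=h^{3/2}Qa_0\,\zeta\,e^{i(\Phi_*(t,s)+qd)/h}$$
and $\zeta$ is a cut-off function equal to $1$ near $x_0$. The exponential has modulus at most $G:=e^{-\varkappa(t^2+s^2+d)/h}$. As $c_L^2(p^2+q^2)=1$, the phase satisfies the eikonal equation for the speed $c_L$ up to $O(|t|+|s|+d)$. Hence $|\mathcal L\mathbf B^L|\le Ch^{-1}G$, with a smaller $\varkappa$. Since
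\begin{equation}\label{eq:layer}
\|G(t)\|_2\le Ch^{3/4}e^{-\varkappa t^2/h},
\end{equation}
we get $\int\|\mathcal L\mathbf B^L\|_2\,dt=O(h^{1/4})$. The first derivatives of $\mathbf B^L$ are $O(h^{-1/2})G$, so also $\|\mathbf B^L(t)\|_E=O(h^{1/4})$.

\smallskip\noindent{\bf Step 3. The boundary values.}
Let $\mathbf g(t,s)$ be the trace of $\mathbf B^{\rm in}+\mathbf B^{\rm out}+\mathbf B^L$ on $\partial\Omega$. It is exponentially small, with all its derivatives, away from $(0,x_0)$. Near this point, in both cases, its leading term is $ih^{1/2}a_0e^{i\Phi_*/h}$ times the left side of \eqref{eq:cancel}, and so it vanishes.

The remaining terms contain one of the additional factors $O(|t|+|s|)$, $O(h)$, or $h^{-1}O((|t|+|s|)^3)$. The last comes from the difference between a phase and $\Phi_*$. Each of them gains $h^{1/2}$, and therefore
$$|\partial_{t,s}^j\mathbf g|\le Ch^{1-j}e^{-\varkappa(t^2+s^2)/h},\qquad j=0,1,2 .$$
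Let $\mathbf G=\mathbf g(t,s)\zeta_0(d/h)$, where $\zeta_0$ is a smooth compactly supported function with $\zeta_0(0)=1$. Up to exponentially small terms, $|\mathcal L\mathbf G|\le Ch^{-1}G$ and the first derivatives of $\mathbf G$ are $O(1)G$. By \eqref{eq:layer}, $\int\|\mathcal L\mathbf G\|_2\,dt=O(h^{1/4})$ and $\|\mathbf G(t)\|_E=O(h^{3/4})$.

We set $\mathbf W=\mathbf B^L-\mathbf G$. The stated estimates follow from the above and Lemma~\ref{lem:beam}, because $\mathbf B^L$ is exponentially small in $\Omega$ at time $-t_1$.
\end{proof}

\subsection{Main results for $\lambda\ge2\mu$}
\begin{proof}[\bf Proof of Theorem~\ref{thm:beam}]
Fix $T>0$ and $0<\eta\le\gamma_c/2$. By Lemma~\ref{lem:long} there is a regular ray of length larger than $c_TT$ whose incidence angles not exceeding $\gamma_c$ have sum at most $\eta$. We run along it with speed $c_T$. On its first leg we put a transversal beam $\mathbf B_0$ with $e(\mathbf B_0)=1$. Lemma~\ref{lem:reflect} gives transversal beams $\mathbf B_1,\mathbf B_2,\dots$ on the next legs, all with $e(\mathbf B_j)\le1$.

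Let $\phivect$ be the Lam\'e wave whose initial data are those of $\mathbf B_0$, cut off near $\partial\Omega$. Then $\|\phivect(0)\|_E\to1$ as $h\to0$. We cover $[0,T]$ by finitely many consecutive intervals, each of which is either free of reflections or an interval given by Lemma~\ref{lem:reflect}.

On an interval of the first kind, the current beam $\mathbf B_j$ is exponentially small near $\partial\Omega$. We cut it off and apply \eqref{eq:duhamel} and Lemma~\ref{lem:beam}. This shows that $\|\phivect-\mathbf B_j\|_E$ increases by at most $o(1)$.

On an interval of the second kind we apply \eqref{eq:duhamel} to $\mathbf U=\mathbf B_j+\mathbf B_{j+1}+\mathbf W$. The beam $\mathbf B_{j+1}$ is exponentially small in $\Omega$ at the left endpoint, and so is $\mathbf B_j$ at the right one. Hence $\|\phivect-\mathbf B_j-\mathbf B_{j+1}\|_E$ on the interval, and $\|\phivect-\mathbf B_{j+1}\|_E$ at its right endpoint, exceed the initial value of $\|\phivect-\mathbf B_j\|_E$ by at most $C_0\gamma+o(1)$ if $\gamma\le\gamma_c$, and by at most $o(1)$ otherwise.

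Adding up, at each time in $[0,T]$ the wave $\phivect$ differs from a sum of transversal beams by at most $C_0\eta+o(1)$ in the norm $\|\cdot\|_E$. These beams are divergence free, so \eqref{eq:div} gives
$$\sup_{0\le t\le T}\|\Div\phivect_t\|_{H^{-1}}\le C_0\eta+o(1).$$
By Lemma~\ref{lem:compare}, letting $h\to0$, we get $\|S(T)\|\ge1-C_0\eta\,(\alpha\beta T/2)^{1/2}$. Since $\eta$ is arbitrary and $S(T)$ is a contraction, $\|S(T)\|=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:no}]
If $\lambda\ge2\mu$ then $c_L\ge2c_T$, that is $\gamma_c\le\pi/6$. By Proposition~\ref{prop:V} every domain satisfies the hypothesis of Theorem~\ref{thm:beam}.
\end{proof}

\section{Materials with $\lambda<2\mu$}\label{sec:yes}
In this section we fix $\gamma_*\in(\pi/6,\pi/2)$, and call a reflection \emph{active} if its incidence angle lies in $(0,\gamma_*)$. We build a domain with three slender horns in which every long ray has an active reflection.

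\subsection{The domain}
Take a scalene triangle $P_1P_2P_3$ so close to an equilateral one that its angles $A_i$ are acute and satisfy
$$A_i<2\gamma_*,\qquad\pi/2-A_i<\gamma_* .$$
Choose $\rho\in(0,1)$ so small that the discs $D_i$ of radius $\rho$ centred at $P_i$ are disjoint and
\begin{equation}\label{eq:angles}
\angle QQ'Q''<2\gamma_*\quad\text{whenever }Q'\in D_j\text{ and }Q,Q''\in\textstyle\bigcup_{i\ne j}D_i .
\end{equation}
Let $2w_j$ be the length of the side opposite to $P_j$, and $\evect_j$ its outward normal. We use coordinates $(x,y)$ centred at the midpoint of this side, with the $x$--axis along $\evect_j$, and attach to the side the infinite horn
$$H_j=\{x\ge0,\ |y|<f_j(x)\},\qquad f_j(x)=w_je^{-\delta x}.$$
Its walls are strictly concave as seen from inside. They make with the axis the angle $\vartheta_j(x)=\arctan(\delta f_j(x))$. We set $\bar\vartheta=\max_j\vartheta_j(0)$, and fix $\delta>0$ so small that:
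\begin{itemize}
\item[(a)] $2\bar\vartheta<\min\{\gamma_*,A_1,A_2,A_3\}$ and $2w_j\tan\bar\vartheta<\rho/4$ for all $j$;
\item[(b)] on both walls issuing from $P_i$ one has $\nvect\cdot\evect_j<0$ for each $j\ne i$;
\item[(c)] the ray which runs along the axis of $H_j$ towards the triangle first meets the boundary at a point other than a vertex, and is actively reflected there.
\end{itemize}

Condition (b) is immediate on the walls of $H_j$. On the other wall issuing from $P_i$, the normal makes an angle at most $\bar\vartheta$ with $P_j-P_i$, and $(P_j-P_i)\cdot\evect_j<0$.

To check (c), consider the limit $\delta=0$, in which the horns are half-strips. As the triangle is scalene, the axis of $H_j$ misses $P_j$ and leaves the triangle through the interior of a side $P_iP_j$. It then meets the wall of the half-strip over this side which issues from $P_j$, with incidence angle $\pi/2-A_i\in(0,\gamma_*)$. This persists for small $\delta$.

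By (a), the complement of the region has a convex corner at each $P_i$. We round it off inside a disc of radius less than $\rho/4$, small enough not to affect (c). We do so in such a way that the two walls issuing from $P_i$ become a single smooth strictly concave arc $\Gamma_i$. Its normal turns by less than $\pi$, so $\Gamma_i$ lies on one side of each of its tangents, and (b) holds on the whole of $\Gamma_i$.

By (c) and continuity there is $\eta>0$, with $\eta<f_j(1)$ for all $j$, such that
\begin{equation}\label{eq:pencil}
\begin{gathered}
\text{if a ray crosses $x=1$ in $H_j$ with $\dot x<0$ and $|y|+|\dot y|<\eta$,}\\
\text{then its next reflection is active.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:horn}
There is $X>1$ with the following property. A ray in one of the infinite horns which leaves $x=1$ with $\dot x>0$ and $|y|+|\dot y|\ge\eta$ does not reach $x=X$ while $\dot x$ remains positive.
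\end{lem}
\begin{proof}
We drop the index $j$. Since $f$ decays exponentially, a straight line which stays in the closed horn for $1\le x\le X_1$ tends to the axis as $X_1\to\infty$. So, for a suitable $X_1=X_1(\eta)$, the ray has a first reflection at an abscissa $x_1\le X_1$.

Let $x_k$ be the abscissa of the $k$-th reflection and $\varphi_k$ the angle between the outgoing velocity and the positive $x$--axis. By concavity the reflections alternate between the two walls, and
\begin{equation}\label{eq:turn}
\varphi_1\ge\vartheta(x_1)\ge\vartheta(X_1),\qquad\varphi_{k+1}=\varphi_k+2\vartheta(x_{k+1})\quad\text{if }\varphi_k\le\pi/2 .
\end{equation}
While $\varphi_k<\pi/2$,
$$x_{k+1}-x_k\le\frac{2f(x_k)}{\tan\varphi_k}=\frac{2\tan\vartheta(x_k)}{\delta\tan\varphi_k}\le\frac{4\vartheta(x_k)}{\delta\,\vartheta(X_1)} .$$
By \eqref{eq:turn}, the sum of $\vartheta(x_k)$ over these $k$ is at most $\bar\vartheta+\pi/4<2$. Hence any $X>X_1+8/(\delta\vartheta(X_1))$ works.
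\end{proof}

Finally we close each horn beyond $x=X$ by a smooth symmetric cap. We choose it so that $\nvect\cdot\evect_j<0$ on the cap, and so that the curvature has exactly one zero, a simple one, on each side of the axis. This defines a bounded smooth simply connected domain $\Omega_*$, whose boundary has no contact of infinite order with its tangents.

\subsection{The rays of $\Omega_*$}
\begin{prop}\label{prop:active}
There is $T>0$ such that every generalized ray of length $T$ in $\Omega_*$ has an active reflection.
\end{prop}
\begin{proof}
Otherwise, by (R3), there is a generalized ray defined for all $t\in\R$ without active reflections. By (R2), its coordinate $x$ is a concave function of $t$ while the ray stays in the part $\{x\ge\rho/4\}$ of a horn.

\smallskip\noindent{\bf Step 1. The ray never reaches $x=X$.}
Suppose that it does. If it stayed in the part $\{x>1\}$ of that horn for all $t\in\R$, then $x$ would be concave and bounded, hence constant. This is impossible, because the ray would then be reflected, and each reflection in the horn changes $\dot x$.

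So, reversing time if needed, the ray leaves $x=1$ and reaches $x=X$ without returning to $x=1$ in between. By concavity $\dot x>0$ until it first reaches $X$. Lemma~\ref{lem:horn} then gives $|y|+|\dot y|<\eta$ at $x=1$. By \eqref{eq:pencil} the reversed ray has an active reflection, a contradiction.

Consequently the ray only meets the strictly concave arcs $\Gamma_i$, and by (R1) it is a polygonal line.

\smallskip\noindent{\bf Step 2. The ray never enters $\{x>\rho/2\}$ in a horn.}
Suppose that it does. By \eqref{eq:turn} each reflection after the first increases the angle with the positive axis by at least $2\vartheta_j(X)$, as long as $\dot x\ge0$. So $x$ cannot be nondecreasing for ever. Being concave, and by reversibility, $x$ exceeds $\rho/2$ during a bounded time interval and attains its maximum there at a reflection.

At this reflection let $\vartheta$ be the angle of the wall and $\gamma'$ the signed incidence angle. The incoming and outgoing values of $\dot x$ are $\sin(\gamma'+\vartheta)\ge0$ and $\sin(\gamma'-\vartheta)\le0$. Hence $|\gamma'|\le\vartheta<\gamma_*$. Since the reflection is not active, $\gamma'=0$.

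The ray therefore leaves the wall along its normal. By (a) it meets the opposite wall at an abscissa larger than $\rho/4$. If $\vartheta'$ is the angle of the wall there, the incidence angle is $\vartheta+\vartheta'\in(0,\gamma_*)$, a contradiction.

\smallskip\noindent{\bf Step 3. Conclusion.}
By Step 2, every reflection point lies on some $\Gamma_i\cap D_i$. Two consecutive ones lie on different arcs, because $\Gamma_i$ is on one side of each of its tangents. By \eqref{eq:angles} all incidence angles are then less than $\gamma_*$, so they are all zero.

Thus two points of different arcs $\Gamma_i$ and $\Gamma_k$ have opposite normals. If $j$ is the third index, (b) gives $\nvect\cdot\evect_j<0$ at both points, which is impossible.
\end{proof}

\subsection{Main results for $\lambda<2\mu$}
\begin{proof}[\bf Proof of Theorem~\ref{thm:yes}]
Since $\lambda<2\mu$, we can take $\gamma_*=\gamma_c$. By Theorem~\ref{thm:LZ} and Proposition~\ref{prop:active}, it remains to check (C) in $\Omega_*$.

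Let $\phivect\in H^1_0(\Omega_*)^2$ satisfy $-\Delta\phivect=\Lambda\phivect$ and $\Div\phivect=0$; we may take $\phivect$ real. As $\Omega_*$ is simply connected, $\phivect=\nabla^\perp\psi$, where $\psi$ is smooth up to the boundary, $\psi=|\nabla\psi|=0$ on $\partial\Omega_*$, and $\Delta\psi+\Lambda\psi$ equals a constant $c_0$.

If $c_0\ne0$, then $\partial\Omega_*$ is real analytic, by the theorem of Kinderlehrer and Nirenberg \cite{KN} on solutions of analytic elliptic equations with zero Cauchy data and nonvanishing right-hand side. The function $y-w_1e^{-\delta x}$ vanishes on an arc of $\partial\Omega_*$, so it would vanish on the whole of it, which is false.

Hence $c_0=0$. The extension of $\psi$ by zero is then a compactly supported solution of the Helmholtz equation in $\R^2$, so $\psi=0$. This proves (C).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:orbit}]
The existence statement is Proposition~\ref{prop:V}. For optimality, let $\gamma_*\in(\pi/6,\pi/2)$. The curvature of $\partial\Omega_*$ has only simple zeros, so a segment contained in $\overline{\Omega_*}$ can touch the boundary between its endpoints only at strictly concave points. A double normal of $\Omega_*$, or a V--orbit with incidence angle at least $\gamma_*$, would therefore give a periodic generalized ray without active reflections. Proposition~\ref{prop:active} excludes both.
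\end{proof}

\end{document}
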